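\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\dr}{\operatorname{dr}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Yf}{Y_{\mathrm{fix}}}
\newcommand{\Yp}{Y_{\mathrm{per}}}
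\newcommand{\Yn}{Y_{\mathrm{nr}}}

\title[The exact nuclear dimension for topological flows]{The exact nuclear dimension of $C^*$-algebras associated to topological flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the nuclear dimension of $C_0(Y)\rtimes\R$ for an arbitrary flow on a finite dimensional, second countable, locally compact Hausdorff space $Y$. Up to the distinction between the values $0$ and $1$, it is the largest of $\dim\Yf+1$, $\dim\Yp$ and $\dim\Yn-1$, where the three sets consist of the fixed, the periodic and the non-recurrent points. In particular it is at most $\dim Y+1$. This bound is optimal, and replaces the quadratic bound of Hirshberg and Wu. We deduce the corresponding formula for homeomorphisms and a linear bound for orientable line foliations. Along the way we show that the nuclear dimension of an extension is at most the maximum of the nuclear dimension of the ideal and the decomposition rank of the quotient.
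\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The nuclear dimension of Winter and Zacharias \cite{WZ} extends covering dimension to $C^*$-algebras. Its finiteness is the regularity hypothesis in the classification of simple nuclear $C^*$-algebras, and for simple algebras its value is understood: it is $0$, $1$ or $\infty$ \cite{CETWW,CE}. For non-simple algebras, exact values are much harder to obtain. Even for the Toeplitz algebra, a new idea was needed to decide between $1$ and $2$ \cite{BW}.

Crossed products illustrate the gap. On finite dimensional spaces, finite nuclear dimension was proved for minimal homeomorphisms in \cite{ToW}, for free $\Z^m$-actions in \cite{Sz}, and for free flows in \cite{HSWW}. Hirshberg and Wu removed freeness. For a space of dimension $d$ they obtained the bound $2d^2+6d+4$ for homeomorphisms \cite{HW1}, and the bound $5d^2+12d+6$ for flows \cite[Theorem 8.1]{HW2}. Their later work \cite{HW3} covers many more groups, again with a bound which is not linear. We know of no better estimates for general flows or homeomorphisms. A recent preprint \cite{OAI} shows that a separable algebra with finite nuclear dimension and no elementary subquotients has nuclear dimension at most one. For a flow, that hypothesis rules out all locally closed orbits, and in particular all fixed and periodic points.

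In this paper we determine the nuclear dimension for every flow $\alpha$ on a finite dimensional, second countable, locally compact Hausdorff space $Y$. Let $\Yf$ be the set of fixed points, and let $\Yp$ be the set of periodic points which are not fixed. Let $\Yn$ be the set of \emph{non-recurrent} points, that is, points $y$ for which there is no sequence with $|t_j|\to\infty$ and $\alpha_{t_j}(y)\to y$. With the convention $\dim\varnothing=-1$, put
\[
 m(\alpha)=\max\{\dim\Yf+1,\ \dim\Yp,\ \dim\Yn-1\}.
\]
We prove in Theorem~\ref{thm:main} that
\[
 \dimnuc(C_0(Y)\rtimes\R)=\max\{m(\alpha),1\},
\]
unless the crossed product is AF, in which case the value is $0$. The exception does not occur for compact $Y$. It follows that
\[
 \dimnuc(C_0(Y)\rtimes\R)\le\dim Y+1,
\]
with equality for the trivial flow. The number $m(\alpha)$ is realized as the dimension of a commutative hereditary subalgebra of a quotient. So for these algebras, such subalgebras are the only obstruction to having nuclear dimension at most one, as asked in \cite[Problem LXXXI]{STW}.

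For a homeomorphism of $X$ we obtain a similar formula, and the optimal bound $\dim X+1$ (Corollary~\ref{cor:Z}). For instance, the $C^*$-algebra of the lamplighter group has nuclear dimension one. For an orientable line foliation of $Y$ we obtain the bound $\dim Y$ (Corollary~\ref{cor:foliation}).

The proof requires a new result on extensions. It is open whether $\dimnuc D=\max\{\dimnuc J,\dimnuc D/J\}$ for every ideal $J$ of a $C^*$-algebra $D$; see \cite[Problem LXXXII]{STW}. This was verified for the Toeplitz algebra in \cite{BW}, and for essential extensions of commutative algebras by the compact operators or by stable Kirchberg algebras in \cite{GT,ENSW}. For full extensions with stable ideal, Evington, Faurot and Schafhauser \cite{EFS} recently obtained the bound $\max\{\dimnuc J+1,\operatorname{fdim}_{\mathrm{nuc}}D/J\}$, where the second term is a variant of nuclear dimension. We show in Theorem~\ref{thm:ext} that for all separable $D$,
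\[
 \dimnuc D\le\max\{\dimnuc J,\ \dr(D/J)\},
\]
where $\dr$ is the decomposition rank of \cite{KW}. This computes the nuclear dimension of every separable type I algebra. It does not settle the general problem, since the quotient may have infinite decomposition rank.

Here is an outline of the proof. In \cite{HW1,HW2}, short orbits are separated from long ones and the numbers of colors needed for the two parts are added. One cannot simply insert the extension theorem at this point. It needs approximations on the long orbits which are much finer than those on the short ones, and this in turn raises the threshold between short and long.

We start instead from the minimal sets. Near each of them there are approximations of decomposition rank type, and these can be used to cut the nearby orbits. Finitely many such cuts catch every orbit, but overlapping cuts cannot be used together. We choose between them by a map $\sigma$ from $Y$ to a product of star-shaped graphs, which varies so slowly along orbits that it acts as a central parameter. Each graph adds one to the dimension, and the number of graphs needed to catch the periodic orbits is governed by the dimension of their orbit space. This accounts for the term $\dim\Yp$. All approximations are fixed before $\sigma$, so there is no circularity. After cutting, only orbit segments of bounded length remain. Their algebra has dimension at most $\dim Y-1$, which already gives the bound $\dim Y+1$. To reach the exact value, we use the fact that a recurrent segment has many near copies along its orbit. The copies supply large matrix algebras, in which two colors suffice.

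Several ideas come from earlier work. The use of Lin's theorem to recycle a color is due to Brake and Winter \cite{BW}. Absorbing a fine cover into a coarse one, color by color, is modeled on the union theorem of \cite{BD}. Cutting orbits goes back to Putnam \cite{Put}, and general position along orbits to \cite{Lind,Sz}. As in \cite{HW2}, we rely on the long thin covers of \cite{BLR,KR}. Dimension reduction by a large tensor factor originates in \cite{TiW}, and the use of two weights $h$ and $1-h$ in \cite{SWW,BBSTWW}. We prove the version we need directly, and do not use \cite{OAI} or \cite{EFS}.

\section{Preliminaries}

Throughout, $Y$ is a second countable, locally compact Hausdorff space of finite covering dimension, with a fixed compatible metric, and $\alpha$ is a flow on $Y$.

We use the following facts about separable metrizable spaces \cite{Eng}. Dimension is monotone, and the dimension of a countable union of compact sets is the supremum of their dimensions. If $X$ is compact and nonempty, then $\dim(X\times[0,1])=\dim X+1$. If $X$ is compact and $\dim X\le d$, then the maps $X\to\R^{d+1}$ which omit $0$ are dense. For such $X$ and any $k>d$, Ostrand's theorem \cite{Ost} says that every open cover is refined by $k$ finite families of pairwise disjoint closed sets, such that each point is interior to a member of at least $k-d$ of the families. For $k=d+1$ we speak of a \emph{$(d+1)$-colored refinement}, and likewise of a $(d+1)$-colored partition of unity.

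Neither $\dimnuc$ nor $\dr$ increases under quotients, hereditary subalgebras, stabilization or inductive limits. For separable algebras, both vanish exactly on the AF algebras, and both equal the dimension of the spectrum in the continuous trace case \cite{KW,WZ}. We write $M_\infty=\ell^\infty(M)/c_0(M)$. A completely positive (c.p.) order zero map $\varphi\colon E\to M$ on a finite dimensional algebra has the form $\varphi=h\rho$. Here $h=\varphi(1)$, the \emph{supporting homomorphism} $\rho\colon E\to M^{**}$ commutes with $h$, and $\rho(1)$ is the support of $h$. Contractive (c.p.c.) order zero maps on $E$ lift along quotient maps, and in particular from sequence algebras; see \cite{WZ0,WZ}.

A map $\theta\colon D\to M$ is \emph{$(n+1)$-colored} if $\theta=\sum_{i=0}^n\varphi_i\psi_i$, where the $\psi_i\colon D\to E_i$ are c.p.\ maps to finite dimensional algebras and the $\varphi_i$ are c.p.\ of order zero. By rescaling each matrix summand, we can \emph{normalize} $\theta$ so that
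\begin{equation}\label{eq:norm}
 \|\varphi_i(x)\|=\|\varphi_i(1)\varphi_i(x)\|=\|x\|\quad(x\in E_i),\qquad \|\psi_i\|\le\|\theta\|.
\end{equation}
For a c.p.c.\ map $\Phi\colon D\to M$ and a finite set $F\subset D$, put
\[
 d_n(\Phi,F)=\inf_\theta\ \max_{a\in F}\|\Phi(a)-\theta(a)\|,
\]
where $\theta$ runs over the $(n+1)$-colored maps of norm at most $4(n+1)$. By Arveson's theorem, this number does not change if $\Phi$ is restricted to a subalgebra containing $F$. The norm bound makes it continuous in $F$. So we may always take $F$ to consist of self-adjoint contractions in a given dense $*$-subalgebra, and we do so without comment.

The value of the norm bound is immaterial, because $\theta(e\,\cdot\,e)$ has norm at most $\|\theta(e^2)\|$ for $e\ge0$. Let $J\subset D$ be a separable subalgebra, and let $\Phi_m\colon D\to M_m$ be c.p.c.\ maps with $d_n(\Phi_m,F)\to0$ for every finite $F\subset J$. Letting $e$ run through an approximate unit of $J$, we find $(n+1)$-colored \emph{contractions} $\theta_m$ with $\theta_m-\Phi_m\to0$ pointwise on $J$. In particular, a separable algebra has nuclear dimension at most $n$ if and only if $d_n(\id,F)=0$ for all $F$.

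\begin{lem}\label{lem:orth}
For every $\eps>0$ there is $\gamma>0$ with the following property. Let $\varphi_1,\varphi_2$ be c.p.\ order zero maps of norm at most $3$ from finite dimensional algebras to $M$, with $\|\varphi_1(1)\varphi_2(1)\|\le\gamma$. Then they are within $\eps$ of c.p.\ order zero maps with orthogonal ranges and no larger norms.
\end{lem}

\begin{proof}
Write $\varphi_j=h_j\rho_j$ and $b_j=(h_j-\eps/2)_+$, and let $g(t)=\min\{2t/\eps,1\}$. Put $z=(1-g(h_2))b_1^{1/2}$, so that $b_2z=0$. Since $g(h_1)b_1=b_1$ and $\|g(h_2)g(h_1)\|\le4\gamma/\eps^2$, we have
\[
 (1-8\gamma/\eps^2)b_1\le z^*z\le b_1 .
\]
For small $\gamma$, then, $z^*z$ and $b_1$ generate the same hereditary subalgebra. If $z=v|z|$, then $\operatorname{Ad}v$ maps it isomorphically onto $\overline{zMz^*}$. Moreover $\|vb_1^{1/2}-b_1^{1/2}\|\le\|b_1^{1/2}-|z|\|+\|z-b_1^{1/2}\|$, which tends to $0$ with $\gamma$. The maps $vb_1\rho_1(\cdot)v^*$ and $b_2\rho_2$ are as required.
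\end{proof}

A \emph{tight $(n,\delta)$-approximation} of $F\subset B$ consists of c.p.c.\ maps $\psi_i\colon B\to E_i$ and c.p.c.\ order zero maps $\varphi_i\colon E_i\to B$, for $0\le i\le n$ and with $E_i$ finite dimensional, such that
\[
 \Big\|a-\sum_i\varphi_i\psi_i(a)\Big\|\le\delta,\qquad
 \|\varphi_i(1)a-\varphi_i\psi_i(a)\|\le\delta\qquad(a\in F).
\]

\begin{lem}\label{lem:tight}
Let $F\subset B$ be finite and let $\delta>0$.
\begin{enumerate}
\item If $\dr B\le n$, then $F$ has a tight $(n,\delta)$-approximation.
\item Suppose that $B$ is a $C(X)$-algebra with AF fibers, with $X$ compact metrizable. Then $X$ is covered by the interiors of finitely many closed sets $X_l$ with the following property. There are a c.p.c.\ map $\psi_l\colon B\to E_l$ and a c.p.c.\ order zero map $\varphi_l\colon E_l\to B$ such that $a-\varphi_l\psi_l(a)$ and $\varphi_l(1)a-\varphi_l\psi_l(a)$ have norm at most $\delta$ in each fiber over $X_l$, for $a\in F$. Moreover, $\dr B\le\dim X$.
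\end{enumerate}
\end{lem}

\begin{proof}
(1) Take an approximation $\varphi\psi$ of $F\cup\{a^2\mid a\in F\}$ with $\varphi=\sum\varphi_i$ contractive. Since $\varphi(\psi(a))^2\le\varphi(\psi(a)^2)\le\varphi\psi(a^2)$, the element $\psi(a)$ is nearly in the multiplicative domain of $\varphi$. Thus $\varphi(1_{E_i})\varphi\psi(a)$ is close to $\varphi(1_{E_i}\psi(a))=\varphi_i\psi_i(a)$; compare \cite{KW}.

(2) In each fiber, choose a finite dimensional subalgebra nearly containing $F$, lift its inclusion to an order zero map, and use upper semicontinuity of the norm. Patching with a colored partition of unity gives the last statement, which is also in \cite{Car}.
\end{proof}

We write $A(Y)=C_0(Y)\rtimes\R$, and call the elements of $C_c(Y\times\R)$ \emph{kernels}. The product is $(ab)(y,t)=\int a(y,s)b(\alpha_{-s}y,t-s)\,ds$. A kernel supported in $Y\times[-L,L]$ has \emph{propagation} at most $L$, and then $\|a\|\le2L\|a\|_\infty$. The \emph{path} of $(y,t)$ is the orbit arc from $\alpha_{-t}y$ to $y$.

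For an open set $O\subset Y$, the pairs whose paths lie in $O$ form an open subgroupoid of $Y\rtimes\R$. A \emph{kernel in $O$} is one supported in this subgroupoid, and $A(O)\subset A(Y)$ is the closure of the set of these kernels. A kernel which merely vanishes outside the subgroupoid also lies in $A(O)$. A parameter space $T$ always carries the trivial flow, so $A(Y\times T)=A(Y)\otimes C(T)$ for compact $T$.

A \emph{tube} is an open set $U=\alpha_{(-l,l)}(S)$ such that $(s,r)\mapsto\alpha_r(s)$ is a homeomorphism $S\times(-l,l)\to U$. The set $S$ is its \emph{slice}. We have $\dim S\le\dim Y-1$ and $A(U)\cong C_0(S)\otimes\K(L^2(-l,l))$. Let $\per(y)\in[0,\infty]$ denote the least period of $y$. If $\per(y)>2l$, then $y$ lies in the slice of such a tube \cite[Lemma 3.4]{HW2}. We need the following theorem of Kasprowski and R\"uping.

\begin{thm}[{\cite[Theorem 5.2]{KR}; see \cite[Theorem 3.11]{HW2}}]\label{thm:KR}
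For every $L>0$ there is a family of tubes, of multiplicity at most $5(\dim Y+1)$, such that $\alpha_{[-L,L]}(y)$ lies in one of them whenever $\per(y)>20L$.
\end{thm}

A continuous map $f$ from $Y$ to a metric space is \emph{$\lambda$-slow} if $\dist(f(\alpha_ty),f(y))\le\lambda|t|$ for all $y$ and $t$. A bounded $\lambda$-slow function commutes with a kernel $a$ of propagation at most $L$ up to $2L^2\lambda\|a\|_\infty$. For a finite set $I$, let $\Gamma(I)\subset[0,1]^I$ be the \emph{star} of points with at most one nonzero coordinate. Its leaves are the unit vectors $e_\kappa$, for $\kappa\in I$. Stars and their products carry the maximum metric.

\begin{lem}\label{lem:slow}
Let $C_\kappa$, $\kappa\in I$, be compact sets such that the sets $\alpha_{[-L,L]}(C_\kappa)$ are pairwise disjoint. Then there is a $(1/L)$-slow map $\sigma\colon Y\to\Gamma(I)$ which equals $e_\kappa$ near $C_\kappa$. It can be chosen with compact support in any given neighborhood of $\bigcup_\kappa\alpha_{[-L,L]}(C_\kappa)$.
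\end{lem}

\begin{proof}
Take $f_\kappa\colon Y\to[0,1]$ equal to $1$ near $C_\kappa$ and supported sufficiently close to it, and put $\sigma_\kappa(y)=\max_t(1-|t|/L)_+f_\kappa(\alpha_ty)$.
\end{proof}

\section{Merging colors, and extensions}

In this section we show that a tight approximation can absorb a much finer approximation without new colors being needed. The estimates must not depend on the sizes of the finite dimensional algebras involved.

\begin{defn}\label{def:split}
Let $J\subset D$ be a $C^*$-subalgebra, and let $F\subset D$ be a finite set of self-adjoint contractions. An \emph{$(n,\delta)$-splitting of $F$ over $J$} consists of
\begin{itemize}
\item a positive contraction $b\in M(D)$ with $bJ\subset J$ and $bF\subset J$;
\item for $0\le i\le n$, a finite dimensional algebra $E_i$, a c.p.c.\ map $\psi_i\colon D\to E_i$, and c.p.c.\ order zero maps $\varphi_i\colon E_i\to D$ and $\mu_i\colon E_i\to J$.
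\end{itemize}
We require that for all $a\in F$ and all contractions $x\in E_i$, each of
\begin{equation}\label{eq:split}
 [b,a],\quad a-ba-\sum_i\varphi_i\psi_i(a),\quad \varphi_i(1)a-\varphi_i\psi_i(a),\quad b\varphi_i(x)-\mu_i(x)
\end{equation}
has norm at most $\delta$.
\end{defn}

\begin{prop}\label{prop:merge}
For all $n$ and $\eps>0$ there is $\delta>0$ with the following property. Suppose that $D$ is separable and $F\subset D$ has an $(n,\delta)$-splitting over $J$. Then there are finite sets $F'\subset J$ and $F''\subset D$, and $\eps'>0$, such that
\[
 d_n(\Phi,F')<\eps'\ \Longrightarrow\ d_n(\Phi,F)<\eps
\]
for every c.p.c.\ map $\Phi$ on $D$ which is multiplicative on $F''$ up to $\eps'$.
\end{prop}

\begin{proof}
Put $\eps_1=\eps/(4(n+1))$. Choose $\eta\in(0,1)$ so that $2\sqrt\eta\le\eps_1$ and Lemma~\ref{lem:orth} holds for $\eps_1$ with $\gamma=2\eta$. We write $y\approx z$ if $\|y-z\|$ is bounded by a quantity which depends only on $n$, $\eta$ and $\delta$, and tends to $0$ with $\delta$. Below, $a$ ranges over $F$ and $x$ over the unit ball of $E_i$.

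Suppose that the conclusion fails. Then there is an asymptotically multiplicative sequence of c.p.c.\ maps $\Phi_m\colon D\to M_m$ with $d_n(\Phi_m,F)\ge\eps$, and there are normalized $(n+1)$-colored contractions $\theta_m=\sum_i\varphi'_{i,m}\psi'_{i,m}$ with $\theta_m-\Phi_m\to0$ pointwise on $J$. We derive a contradiction for small $\delta$.

Replace $b$ by $e^{1/2}be^{1/2}$, where $e$ is far out in an approximate unit of $J$ which is quasicentral for $b$. Now $b\in J$, the expressions \eqref{eq:split} are $\approx0$, and there are $a'\in J$ with $a'\approx ba\approx ab\approx b^{1/2}ab^{1/2}$.

\emph{Step 1: relations within one color.}
Let $\Phi$ and $\theta_i=\varphi_i'\psi_i'$ be the induced maps into $\prod M_m/\bigoplus M_m$, which we represent faithfully. Then $\Phi$ is a $*$-homomorphism and $\sum\theta_i=\Phi$ on $J$. Take Stinespring dilations $\theta_i=V_i^*\pi_i(\cdot)V_i$ with $\sum V_i^*V_i\le1$. For $y\in J$, expanding gives
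\[
 \sum_i(\pi_i(y)V_i-V_i\Phi(y))^*(\pi_i(y)V_i-V_i\Phi(y))\le0 .
\]
Hence $\theta_i(y)=k_i\Phi(y)=\Phi(y)k_i$, where $k_i=V_i^*V_i$. For $y,y',w,w'\in J$ and $z\in D$ we obtain
\begin{equation}\label{eq:RN}
\begin{gathered}
 \|\theta_i(y)\Phi(z)-\theta_i(w)\|\le\|yz-w\|,\\
 \|\psi_i'(y)\psi_i'(y')-\psi_i'(w)\psi_i'(w')\|\le\|yy'-ww'\|.
\end{gathered}
\end{equation}
For the second inequality, apply $\varphi_i'(1)\varphi_i'(\cdot)$ and use \eqref{eq:norm}. In particular $\psi_i'\mu_i$ has order zero. Lift $\psi_i'\mu_i$ and $\Phi\varphi_i$ to sequences of c.p.c.\ order zero maps.

Fix a large $m$ and a color $i$, and drop both from the notation. We have $\psi'\colon D\to G$ and $\varphi'\colon G\to M$, with $G$ finite dimensional, and the lifts $\nu\colon E\to G$ and $\hat\varphi\colon E\to M$. Put
\[
 t=\psi'(b),\qquad c_a=\psi'(b^{1/2}ab^{1/2}).
\]
By \eqref{eq:split}, we have $b\mu(x)\approx b\varphi(x)b\approx\mu(x)b$ and $\mu(1)a'\approx b\varphi(1)ab\approx\mu(\psi(a))b$. So \eqref{eq:RN} gives
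\begin{equation}\label{eq:rel}
 [t,\nu(x)]\approx0,\qquad \nu(1)c_a\approx\nu(\psi(a))t,\qquad \varphi'(t)\hat\varphi(x)\approx\varphi'(\nu(x)).
\end{equation}
Also, $\Phi_m(a)$ is $\approx$ the sum over all colors of $\hat\varphi\psi(a)+\varphi'(c_a)$. We will approximate this last expression by a $1$-colored map.

\emph{Step 2: cutting $G$ in two.}
Write $\nu=s\lambda$, with $s=\nu(1)$ and supporting homomorphism $\lambda$. Let $g(r)=\min\{r/\eta^2,1\}$. By \eqref{eq:rel} and polynomial approximation, $[t,g(s)\lambda(x)]\approx0$. Therefore the average
\[
 t_1=\int_{U(E)}\lambda(u)g(s)\,t\,g(s)\lambda(u)^*\,du
\]
satisfies $t_1\approx g(s)^2t$. The elements $s$ and $t_1$ almost commute, and lie in the finite dimensional algebra $\lambda(E)'\cap\lambda(1)G\lambda(1)$. Lin's theorem \cite{Lin} says that almost commuting self-adjoint contractive matrices are close to commuting ones, uniformly in the matrix size. So this algebra contains commuting positive contractions $s'\approx s$ and $t'\approx t_1$.

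Let $p=1_{(\eta^2,1]}(s')$, and let $z$ be the inverse of $s'p$ in $pGp$. The elements $p$, $z$, $t'$ commute with one another and with $\lambda(E)$. We have $\|z\|\le\eta^{-2}$ and $zs\approx p$. Since $pg(s')=p$, we get $pt\approx pt_1\approx pt'$, and thus $[p,t]\approx0$. By \eqref{eq:rel},
\[
 pc_a\approx zsc_a\approx z\,\nu(\psi(a))\,t\approx pt'\lambda(\psi(a)).
\]
The right side is self-adjoint and lies in $pGp$, so $[p,c_a]\approx0$.

Let $q=1_{(\eta,1]}((1-p)t(1-p))$. We have $c_a^2\le\psi'(b^{1/2}abab^{1/2})\le t$, and hence $\|c_a(1-p-q)\|\le\sqrt\eta$. Thus, up to an error $\approx0$,
\begin{equation}\label{eq:cut}
 \|c_a-pt'\lambda(\psi(a))-qc_aq\|\le2\sqrt\eta .
\end{equation}

\emph{Step 3: absorbing the corner $pGp$.}
Multiplying the last relation in \eqref{eq:rel} by the supporting homomorphism of $\varphi'$ gives
\begin{equation}\label{eq:mod}
 \varphi'(yt)\hat\varphi(x)\approx\varphi'(y\nu(x))\qquad(y\in G,\ \|y\|\le\eta^{-2}).
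\end{equation}
Let $X=\varphi'(zt'^2)\ge0$. As $zt'^2\approx zt't$, we obtain $X\hat\varphi(x)\approx\varphi'(pt'\lambda(x))$. Taking adjoints shows that $\hat\varphi(x)X$ is $\approx$ the same element, so $[X,\hat\varphi(x)]\approx0$. Write $\hat\varphi=h\rho$ and define
\[
 \tilde\varphi(x)=\rho(x)\Big(h+\int_{U(E)}\rho(u)h^{1/2}Xh^{1/2}\rho(u)^*\,du\Big).
\]
The bracket is positive and commutes with $\rho(E)$, so $\tilde\varphi\colon E\to M$ is c.p.\ of order zero. By polynomial approximation, $[X,h^{1/2}\rho(u)]\approx0$, and so
\begin{equation}\label{eq:tilde}
 \tilde\varphi(x)\approx\hat\varphi(x)+\varphi'(pt'\lambda(x)).
\end{equation}

Let $y$ be the inverse of $qtq$ in $qGq$. Then $\|y\|\le1/\eta$, and $yt\approx q$ because $qtp\approx0$. By \eqref{eq:mod},
\[
 \varphi'(q)h\approx\varphi'(ys)\approx\varphi'(ys'),\qquad \|ys'\|\le\eta^{-1}\|(1-p)s'\|\le\eta .
\]
Also $\varphi'(q)\varphi'(pt')=0$. So for small $\delta$ we have $\|\varphi'(q)\tilde\varphi(1)\|\le2\eta$ and $\|\tilde\varphi\|\le3$. By Lemma~\ref{lem:orth}, after moving $\tilde\varphi$ and $\varphi'|_{qGq}$ by at most $\eps_1$ each, they combine to an order zero map on $E\oplus qGq$. Compose it with the c.p.c.\ map $w\mapsto(\psi(w),q\psi'(b^{1/2}wb^{1/2})q)$. By \eqref{eq:cut} and \eqref{eq:tilde}, the composition approximates $\hat\varphi\psi(a)+\varphi'(c_a)$ within $3\eps_1$, up to an error $\approx0$. Summing over the colors gives $d_n(\Phi_m,F)<\eps$ for small $\delta$, a contradiction.
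\end{proof}

\begin{lem}\label{lem:ideal}
Let $J$ be an ideal of a separable algebra $D$. If the image of $F$ in $D/J$ has a tight $(n,\delta)$-approximation, then $F$ has an $(n,2\delta)$-splitting over $J$.
\end{lem}

\begin{proof}
Lift the order zero maps of the approximation to order zero maps $\bar\varphi_i\colon E_i\to D$, and compose the $\psi_i$ with the quotient map. Let $e=(e_m)\in J_\infty$ be given by a quasicentral approximate unit. Then $e$ commutes with $D$, and $\|(1-e)y\|=\|y+J\|$ for $y\in D$. The maps $(1-e)\bar\varphi_i$ into $D_\infty$ and $e(1-e)\bar\varphi_i$ into $J_\infty$ have order zero. Lift them to sequences of order zero maps. For large $m$, their $m$-th terms and $b=e_m$ form the splitting.
\end{proof}

\begin{thm}\label{thm:ext}
If $J$ is an ideal of a separable $C^*$-algebra $D$, then
\[
 \dimnuc D\le\max\{\dimnuc J,\ \dr(D/J)\}.
\]
\end{thm}

\begin{proof}
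Let $n$ be the right side, assumed finite. Combine Lemma~\ref{lem:tight}(1), Lemma~\ref{lem:ideal} and Proposition~\ref{prop:merge} with $\Phi=\id_D$.
\end{proof}

\begin{cor}
The nuclear dimension of a separable type I $C^*$-algebra is the supremum of the dimensions of the spectra of its continuous trace subquotients.
\end{cor}

\begin{proof}
The lower bound follows from the permanence properties. For the upper bound, use transfinite induction along a composition series with continuous trace quotients, applying Theorem~\ref{thm:ext} at successor steps.
\end{proof}

For example, every extension of $C(\T)$ by $C(\T)\otimes\K$ has nuclear dimension one. This covers the first of the two graph algebras singled out as open cases in \cite{ENSW,EFS}.

\section{Periodic and non-recurrent points}

Here we prove the lower bound, and record the structure of $\Yp$ for later use. The set of points of period at most $R$ is closed, since it consists of the points fixed by some $t\in[R/2,R]$. The set $\Yn$ is invariant and $\sigma$-compact, being the union of the closed sets
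\[
 W_k=\{y\mid\dist(\alpha_ty,y)\ge1/k\text{ whenever }|t|\ge k\}.
\]

\begin{lem}\label{lem:per}
The set $\Yp$ is a countable union of compact invariant sets $Z_k$ with the following property. There is a compact set $\Sigma_k\subset Z_k$, on which $\per$ is continuous, such that $(s,r)\mapsto\alpha_{r\per(s)}(s)$ is a homeomorphism $\Sigma_k\times\R/\Z\to Z_k$. If $Z\subset\Yp$ is a nonempty compact invariant set with bounded periods, then $Z/\R$ is compact metrizable and $\dim Z/\R\le\dim\Yp-1$.
\end{lem}

\begin{proof}
Fix rationals $0<a<b<2a$, and consider the locally compact invariant set $Y'=\{a<\per\le b\}$. If $y_j\to y$ in $Y'$, then any limit point of $\per(y_j)$ is a multiple of $\per(y)$ in $[a,b]$, so it equals $\per(y)$. Thus $\per$ is continuous on $Y'$.

Take a tube $\alpha_{(-l,l)}(S)$ in $Y'$ with $y\in S$. A small compact neighborhood $\Sigma$ of $y$ in $S$ meets each orbit at most once. Otherwise we could find $y_j\to y$ and $\alpha_{t_j}y_j\to y$ with $l\le t_j\le\per(y_j)-l$, and $y$ would have a period smaller than $\per(y)$. The set $\alpha_\R(\Sigma)$ is a neighborhood of $y$ in $Y'$ of the required form. Countably many such sets cover $\Yp$.

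The orbit relation on $Z$ is closed, so $Z/\R$ is compact metrizable. It is the union of copies of the compact sets $\Sigma_k\cap Z$, and $\dim\Sigma_k=\dim Z_k-1$.
\end{proof}

\begin{prop}\label{prop:lower}
We have $\dimnuc A(Y)\ge m(\alpha)$.
\end{prop}

\begin{proof}
The algebra $C_0(\Yf\times\R)$ is a quotient of $A(Y)$, which gives the first term. Rescaling time on each orbit identifies the quotient $A(Z_k)$ with $C(\Sigma_k)\otimes(C(\T)\rtimes\R)\cong C(\Sigma_k\times\T)\otimes\K$. Its nuclear dimension is $\dim Z_k$, which gives the second term.

Let $S$ be the slice of a tube, and let $y\in S\cap W_k$. As $y$ is not periodic, it has an open neighborhood $S'$ in $S$ of diameter less than $1/k$ with $\alpha_t(S')\cap S'=\varnothing$ for $0<|t|\le k$. The orbit of any point of $S'\cap W_k$ then meets $S'$ only once. So $\Yn$ is a countable union of sets $\alpha_{[-l/2,l/2]}(\Sigma)$, where $\Sigma$ is a compact subset of the slice of a tube $U=\alpha_{(-l,l)}(S')$ to which the orbits through $\Sigma$ never return. Let $Z$ be the closure of $\alpha_\R(\Sigma)$. Then $Z\cap U=\alpha_{(-l,l)}(\Sigma)$, and $C_0(Z\cap U)$ generates a hereditary subalgebra of $A(Z)$ isomorphic to $C(\Sigma)\otimes\K$. Hence $\dimnuc A(Y)\ge\dim\Sigma$, which gives the third term.
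\end{proof}

\section{Moving orbit segments apart}

The following greedy construction will be used twice: once to place cuts on long orbits, and once to place copies of recurrent segments.

\begin{lem}\label{lem:place}
Given integers $d,q\ge0$ and $N\ge1$, put $N'=(d+1)(N+q(d+1)N)$. Let $0<L\le L_1$, and let $\Sigma_1,\dots,\Sigma_r\subset Y$ be compact sets of dimension at most $d$. For each $k$, let $\mathcal T_k\subset[-L_1,L_1]$ consist of $N'$ numbers at mutual distances greater than $4L$. Suppose that for each $y\in Y$, at most $q$ pairs $(k,t)$ with $|t|\le4L_1$ satisfy $\alpha_t(y)\in\Sigma_k$, and no two of them have the same $k$.

Then each $\Sigma_k$ is a finite union of compact sets $V$ of arbitrarily small diameter, each equipped with a set $\mathcal T_V\subset\mathcal T_k$ of $N$ elements, so that the sets $\alpha_{[t-L,t+L]}(V)$, for all $V$ and all $t\in\mathcal T_V$, are pairwise disjoint.
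\end{lem}

\begin{proof}
Split each $\mathcal T_k$ into $d+1$ equal parts. We treat $k=1,2,\dots$ in turn. The pieces of $\Sigma_k$ will be $(d+1)$-colored, and pieces of color $c$ will use the $c$-th part.

Let $\Xi$ be the compact union of the sets $\alpha_{[t'-L,t'+L]}(V')$ built at earlier stages, and let $y\in\Sigma_k$. If $\alpha_{[t-L,t+L]}(y)$ meets one of these sets, then $\alpha_s(y)\in V'$ for some $s$ with $|s-t+t'|\le2L$, and so $|s|\le4L_1$. There are at most $q(d+1)N$ such triples $(s,V',t')$, and each excludes at most one $t\in\mathcal T_k$. So each part of $\mathcal T_k$ contains $N$ times $t$ with $\alpha_{[t-L,t+L]}(y)\cap\Xi=\varnothing$. The same times work near $y$. Let the pieces of $\Sigma_k$ be a fine $(d+1)$-colored refinement of the cover by these neighborhoods.

Suppose that the sets attached to two pairs $(V,t)$ and $(V',t')$ of stage $k$ meet. As above, $\alpha_s(y)\in V'$ for some $y\in V$ and $|s-t+t'|\le2L$. The hypothesis forces $s=0$. Hence $t=t'$, so $V$ and $V'$ have the same color, and $V=V'$.
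\end{proof}

\begin{cor}\label{cor:marker}
For each $L>0$ there is $R>0$ with the following property. Let $K\subset Y$ be a compact invariant set with no point of period at most $R$, and let $\mathcal U$ be an open cover of $K$. Then there are finitely many compact sets $C_j$, each inside a member of $\mathcal U$, such that every orbit in $K$ meets some $C_j$ and the sets $\alpha_{[-L,L]}(C_j)$ are pairwise disjoint.
\end{cor}

\begin{proof}
Take $d=\dim Y$, $q=5(d+1)$ and $N=1$. Put $L_1=5N'L$ and $R=100L_1$. Apply Theorem~\ref{thm:KR} to $K$ with $5L_1$ in place of $L$, and discard the tubes of length less than $10L_1$. By compactness, there are compact subsets $\Sigma_k$ of the slices of finitely many distinct tubes which together meet every orbit in $K$. If $\alpha_t(y)\in\Sigma_k$ with $|t|\le4L_1$, then $y$ lies in the $k$-th tube and $t$ is determined by $y$. So Lemma~\ref{lem:place} applies with $\mathcal T_k=\{5L,10L,\dots,5N'L\}$. Take for the $C_j$ the sets $\alpha_t(V)$ with $t\in\mathcal T_V$.
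\end{proof}

\section{Open sets containing no compact invariant set}

In this section, $O\subset Y$ is a nonempty open set which contains no nonempty compact invariant set, and $d=\dim Y-1$. We estimate the dimension of $A(O)$, and then that of its inclusion into $A(Y)$, which can be much smaller.

The algebra $A(O)$ is the closure of the increasing union of the algebras $B=A(O_0)$, where $O_0$ is open with compact closure in $O$. Fix such an $O_0$. Choose a compact set $K\subset O$, with $\overline{O_0}\subset\intr K$, of the form
\[
 K=\bigcup_{i=1}^{r_0}\alpha_{[-l_i,l_i]}(\Sigma_i),
\]
where each $\Sigma_i$ is a compact subset of a slice. We call the maximal orbit arcs in $K$ \emph{segments}. Since $K$ contains no full orbit, their lengths are bounded by some $L>0$. The relation of lying on the same segment is closed, so the space $Q$ of segments is compact metrizable. Let $\pi\colon K\to Q$ be the quotient map. As $K$ contains no periodic orbit, $\pi$ is injective on small subsets of slices. After subdividing, we may assume that it is injective on each $\Sigma_i$. Every segment meets some $\Sigma_i$, so $\dim Q\le d$.

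Multiplication by $f\circ\pi$, for $f\in C(Q)$, makes $B$ a $C(Q)$-algebra. The fiber $B_q$ is obtained by restricting kernels to the segment $q$. It is the direct sum of the algebras $\K(L^2(I))$, where $I$ runs over the components of $O_0\cap\pi^{-1}(q)$. Lemma~\ref{lem:tight}(2) therefore gives the following.

\begin{lem}\label{lem:segments}
We have $\dr A(O)\le\dim Y-1$. \qed
\end{lem}

We next describe the algebra which will be supplied by recurrence. Let $H_N=\C\oplus\bigoplus_{c=0}^{d+1}\C^N$, and let $p_*,p_0,\dots,p_{d+1}$ be the projections onto the summands. Let $\Delta'$ be the simplex of probability vectors $w=(w_0,\dots,w_{d+1})$, and put
\[
 \mathcal E_N=\{e\in C(\Delta',B(H_N))\mid e(w)\text{ commutes with }p_c\text{ whenever }w_c=0\}.
\]

\begin{lem}\label{lem:two}
Let $J$ be a $C(X)$-algebra with AF fibers, where $X$ is compact metrizable and finite dimensional. Let $j_N\colon J\to J\otimes\mathcal E_N$ be given by $j_N(x)=x\otimes1$. Then $d_1(j_N,F)\to0$ as $N\to\infty$, for each finite $F\subset J$.
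\end{lem}

\begin{proof}
For $0\le r\le N+1$ let $h_r=\diag(1/N,\dots,r/N)$. For $r\le N$ there is a continuous path of unitaries $U_r(s)$, for $0\le s\le(r+1)/N$, which conjugates $\diag(h_r,s)$ to within $2/N$ of $h_{r+1}$. Indeed, when $s$ is a multiple of $1/N$ we take a permutation which sorts the entries. Between consecutive multiples we interpolate by unitaries acting on two coordinates whose entries differ by at most $1/N$. Thus $V_r(s,s')=U_r(s')^*U_r(s)$ conjugates $\diag(h_r,s)$ to within $4/N$ of $\diag(h_r,s')$, and $V_r(s,s)=1$.

Fix $\delta>0$, and take $X_l,\psi_l,\varphi_l$ as in Lemma~\ref{lem:tight}(2). Call a matrix valued function on $X$ \emph{scattered} if it is a finite sum of pairwise orthogonal positive contractions, each supported in some $X_l$. For $N>\dim X$, Ostrand's theorem gives scattered functions $g_1,\dots,g_N\colon X\to[0,1]$ such that at each point all but at most $\dim X$ of them equal $1$. Then $k=\diag(g_r\cdot r/N)_{r=1}^N$ is scattered. For $r=1,\dots,N$ in turn, conjugate by $V_{r-1}(g_rr/N,r/N)$, acting on the first $r$ coordinates. This restores the $r$-th entry to $r/N$. It costs at most $4/N$, and nothing where $g_r=1$. So $h_N$ is within $4\dim X/N$ of a scattered element of $C(X)\otimes M_N$. Consequently the constant element
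\[
 h=0\oplus h_N\oplus\dots\oplus h_N\in\mathcal E_N
\]
is equally close to a scattered element of $C(X)\otimes\mathcal E_N$.

A block diagonal permutation conjugates $1-h$ to within $1/N$ of $1\oplus h_N\oplus\dots\oplus h_N$. Put $s_c=1-w_0-\dots-w_{c-1}$. For $c=0,\dots,d+1$ in turn, conjugate by $V_N(s_c,s_{c+1})$, acting on the range of $p_c+p_*$. These unitaries lie in $\mathcal E_N$, since the $c$-th one is trivial when $w_c=0$. They move the first entry from $1$ to $0$, at a total cost of $4(d+2)/N$. So $1-h$ is also within $O(1/N)$ of a scattered element.

We have written $1\in C(X)\otimes\mathcal E_N$, up to $O(1/N)$, as a sum of two orthogonal families of positive contractions $k_j$, with $k_j$ supported in $X_{l(j)}$. The $k_j$ are multipliers of $J\otimes\mathcal E_N$ which commute with $J\otimes1$. Hence $x\mapsto\sum_j\varphi_{l(j)}\psi_{l(j)}(x)k_j$ is $2$-colored and has norm at most $2$. It approximates $j_N$ on $F$ within $2\delta+O(1/N)$.
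\end{proof}

\begin{prop}\label{prop:recurrent}
Let $n\ge1$, and suppose that $\dim\Yp\le n+1$ and $\dim\Yn\le n+1$. Then the inclusion $A(O)\to A(Y)$ satisfies $d_n(\mathrm{incl},F)=0$ for every finite $F\subset A(O)$.
\end{prop}

\begin{proof}
We may assume that $F\subset B=A(O_0)$. Fix $\eps>0$, and take $\delta$ from Proposition~\ref{prop:merge}.

\emph{Step 1: a splitting.}
Apply Lemma~\ref{lem:tight}(2) to $F$ and $\delta/2$, obtaining $X_l\subset Q$ and $\psi_l,\varphi_l$ for $1\le l\le m$. Let $\Delta$ be the simplex with vertices $e_1,\dots,e_m$, and let $D=B\otimes C(\Delta)$. The set
\[
 Z=\{(q,\zeta)\in Q\times\Delta\mid |\supp\zeta|\le n+1,\ q\in X_l\text{ for all }l\in\supp\zeta\}
\]
is closed. Let $J$ be the ideal of $D$ corresponding to its complement.

Let $g_s$, indexed by the simplices $s$ of dimension at most $n$, be the coordinate functions of the barycentric subdivision of the $n$-skeleton of $\Delta$. They sum to $1$, those with the same $\dim s$ are orthogonal, and $g_s(\zeta)>0$ implies $s\subset\supp\zeta$. Pick a vertex $l(s)$ of each $s$. The maps $\psi_{l(s)}$ and $g_s\varphi_{l(s)}$, grouped according to $\dim s$, form a tight $(n,\delta/2)$-approximation of $F\otimes1$ in $D/J$. Lemma~\ref{lem:ideal} and Proposition~\ref{prop:merge} give $F'\subset J$ and $\eps'>0$. We may assume that each $x\in F'$ is a kernel $x(y,\zeta,t)$ in $O_0\times\Delta$, which vanishes when $(\pi y,\zeta)\in Z$. Its propagation is at most $L$.

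A continuous map $\xi\colon O_0\to\Delta$ which is constant along paths in $O_0$ defines a $*$-homomorphism
\[
 \Phi_\xi\colon D\to A(Y),\qquad \Phi_\xi(x)(y,t)=x(y,\xi(y),t),
\]
with $\Phi_\xi(a\otimes1)=a$. We use the same notation for maps $\xi$ defined on $Q$. It suffices to find $\xi'$ with $d_n(\Phi_{\xi'},F')<\eps'$. By Lemma~\ref{lem:two}, there is $N$ with $d_n(j_N,F')<\eps'/2$. So it is enough to find $\xi'$ and a $*$-homomorphism $\Psi\colon J\otimes\mathcal E_N\to A(Y)$ with
\begin{equation}\label{eq:goal}
 \|\Phi_{\xi'}(x)-\Psi(x\otimes1)\|<\eps'/2\qquad(x\in F').
\end{equation}
Choose $\gamma>0$ smaller than the distance from $\overline{O_0}$ to $Y\setminus\intr K$, and so small that moving $y$ by less than $\gamma$ changes each $x\in F'$ by less than $\eps'/(5L)$. By uniform continuity of $\pi$, we can also arrange the following: if $V\subset Q$ has small enough diameter, then some $\pi^{-1}(X_l)$ contains every point of $K$ within $\gamma$ of $\pi^{-1}(V)$.

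\emph{Step 2: general position.}
For $f=(f_1,\dots,f_m)\in C(Q,\R^m)$, let $\Omega_j$ be the closed set of points at which $j$ of the coordinates of $f$ coincide. We claim that for a residual set of $f$,
\begin{enumerate}
\item[(a)] no segment in $\Omega_{n+2}$ meets $\Yp\cup\Yn$;
\item[(b)] each orbit contains at most $d$ segments from $\Omega_2$.
\end{enumerate}
For (a), the set $\pi(K\cap(\Yp\cup\Yn))$ is covered by the images of the sets $\Sigma_i\cap\Yp$ and $\Sigma_i\cap\Yn$. So it is a countable union of compact sets of dimension at most $n$. On each of them we ask that finitely many maps $(f_{l_1}-f_{l_0},\dots,f_{l_{n+1}}-f_{l_0})$ omit $0\in\R^{n+1}$. This is an open dense condition.

For (b), the flow carries one slice to another by local homeomorphisms. Hence the $(d+1)$-tuples of distinct segments on a common orbit form a countable union of sets $\{(q_0(s),\dots,q_d(s))\mid s\in\Sigma\}$, where $\Sigma$ is a compact subset of a slice and the $q_r\colon\Sigma\to Q$ are embeddings with disjoint images. For all choices of $l_r\ne l_r'$, we ask that $s\mapsto((f_{l_r}-f_{l_r'})(q_r(s)))_{r=0}^d$ omit $0\in\R^{d+1}$. As the images are disjoint, any small perturbation of this map comes from a small perturbation of $f$. Since $\dim\Sigma\le d$, the condition is open and dense. Baire's theorem proves the claim.

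Fix such an $f$ within $1/(4m)$ of a partition of unity subordinate to the interiors of the $X_l$, and put $C=\Omega_{n+2}\subset\Omega_2$.

\emph{Step 3: copies of the segments in $C$.}
Let $N'$ be as in Lemma~\ref{lem:place}, for the parameters $d$, $q=r_0d(d+1)$ and $(d+1)N$. A point $z\in\Sigma_i\cap\pi^{-1}(C)$ is recurrent and not periodic, by (a). Using (b), we find $N'$ times $t$, at mutual distances greater than $4L$, such that
\begin{itemize}
\item $\alpha_t$ moves each point of $\alpha_{[-2L,2L]}(z)$ by less than $\gamma$;
\item $\alpha_{[t-L,t+L]}(z)$ misses $\pi^{-1}(\Omega_2)$.
\end{itemize}
The same times work near $z$. By compactness, finitely many such lists suffice; let $L_1\ge L$ bound their entries. Cover each $\Sigma_i\cap\pi^{-1}(C)$, with multiplicity at most $d+1$, by compact sets on each of which a single list works. Take them so small that each is met at most once by any orbit arc of length $8L_1$. By (b), each orbit meets these sets at most $q$ times in total. So Lemma~\ref{lem:place} applies, and gives small pieces with $(d+1)N$ times each.

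Project the pieces to $Q$, thicken them slightly, and pass to a $(d+1)$-colored refinement of the resulting cover of $C$. A set of color $c$ keeps the $c$-th batch of $N$ times of a piece containing it. We obtain finitely many small open sets $V_\iota\subset Q$ covering $C$, with colors $c(\iota)\in\{0,\dots,d\}$, and times $t_{\iota,1},\dots,t_{\iota,N}$, with these properties. Sets of the same color have disjoint closures. The map $\alpha_{t_{\iota,r}}$ moves each point of $\alpha_{[-L,L]}(\pi^{-1}\overline{V_\iota})$ by less than $\gamma$. The \emph{copies}
\[
 P_{\iota,r}=\alpha_{t_{\iota,r}}(\pi^{-1}\overline{V_\iota})
\]
are pairwise disjoint and miss $\pi^{-1}(\Omega_2)$. By the choice of $\gamma$, there is an index $l(\iota)$ such that $X_{l(\iota)}$ contains $V_\iota$ and all the sets $\pi(K\cap P_{\iota,r})$.

Choose $\beta_\iota,\beta_\iota'\in C_c(V_\iota)$ with values in $[0,1]$, such that $\beta_\iota'=1$ on $\supp\beta_\iota$ and the interiors of the sets $\{\beta_\iota=1\}$ cover $C$. Choose a continuous map $w\colon Q\to\Delta'$ and an open set $Q'\supset C$ such that
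\begin{itemize}
\item if $c\le d$ and $w_c(q)>0$, then $\beta_\iota(q)=1$ for some $\iota$ of color $c$;
\item $w_{d+1}=0$ on $Q'$, and $\pi^{-1}(Q')$ misses all the copies.
\end{itemize}
Finally, let $\xi(q)\in\Delta$ be proportional to the vector with entries $(f_l(q)-\max_kf_k(q)+\rho)_+$. If $\rho>0$ is small enough, then compactness gives:
\begin{enumerate}
\item[(c)] $(q,\xi(q))\in Z$ for all $q\notin Q'$;
\item[(d)] if $y\in K$ lies in a copy, then $\xi(\pi y)$ is a vertex $e_l$, and $\pi y\in X_l$.
\end{enumerate}

\emph{Step 4: the homomorphism $\Psi$.}
Put $\xi_\iota=\beta_\iota\xi+(1-\beta_\iota)e_{l(\iota)}$, and for $x\in J$ put $x_\iota=\beta_\iota'\Phi_{\xi_\iota}(x)\in B$. If $q\in V_\iota$ and $\beta_\iota(q)=0$, then $(q,\xi_\iota(q))\in Z$, so $\Phi_{\xi_\iota}(x)$ vanishes in the fiber $B_q$. It follows that $x\mapsto x_\iota$ is a $*$-homomorphism. So is
\[
 \Theta\colon J\to B\otimes B(H_N),\qquad \Theta(x)=\Phi_\xi(x)\otimes p_*+\sum_\iota x_\iota\otimes p_{c(\iota)} .
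\]
Consider the fiber over $q$. If $w_c(q)>0$, then the coefficients of $p_c$ and of $p_*$ in $\Theta(x)$ agree there. For $c\le d$ this holds because $\beta_\iota(q)=1$ for some $\iota$ of color $c$. For $c=d+1$, both coefficients vanish by (c). Hence $\Theta(J)$ commutes with the multipliers $e\circ w$, for $e\in\mathcal E_N$, and $\Theta$ extends to $J\otimes\mathcal E_N$.

Let $u_t$ be the canonical unitary multipliers of $A(Y)$. Define a row $v$ over $A(Y)^{**}$, indexed by the standard basis of $H_N$, by
\[
 v_*=1_{\pi^{-1}Q'},\qquad v_{c,r}=\sum_{c(\iota)=c}u_{t_{\iota,r}}1_{\pi^{-1}V_\iota}.
\]
The set $\pi^{-1}Q'$ and the copies are pairwise disjoint. So $v^*v$ is a diagonal projection, and it acts as a unit on the range of $\Theta$. On the relevant entries, $1_{\pi^{-1}V_\iota}$ acts as $\beta_\iota'$. Thus $\Psi=v\Theta(\cdot)v^*$ is a $*$-homomorphism into $A(Y)$, and
\[
 \Psi(x\otimes1)=\Phi_\xi(x)+\sum_{\iota,r}u_{t_{\iota,r}}x_\iota u_{t_{\iota,r}}^*.
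\]

\emph{Step 5: the map $\xi'$.}
For $y\in O_0$ outside the copies, put $\xi'(y)=\xi(\pi y)$. For $y\in O_0\cap P_{\iota,r}$, write $y'=\alpha_{-t_{\iota,r}}(y)$ and $q'=\pi y'$, and put
\[
 \xi'(y)=\beta_\iota'(q')\,\xi_\iota(q')+(1-\beta_\iota'(q'))\,\xi(\pi y).
\]
By the choice of $\gamma$, the map $\alpha_{-t_{\iota,r}}$ sends any path in $O_0$ through $y$ into $\intr K$, and hence into the segment $q'$. It follows that $\xi'$ is continuous and constant along paths in $O_0$.

We compare the kernels of $\Phi_{\xi'}(x)$ and $\Psi(x\otimes1)$ at $(y,t)$, for $x\in F'$. They agree if $y$ is outside the copies. For $y\in P_{\iota,r}$, the second kernel equals $\beta_\iota'(q')x(y',\xi_\iota(q'),t)$. If $\beta_\iota'(q')=1$, the first equals $x(y,\xi_\iota(q'),t)$, and the two differ by less than $\eps'/(5L)$. If $\beta_\iota'(q')<1$, then $\xi_\iota(q')=e_{l(\iota)}$, so the second kernel vanishes. The first vanishes too. This is clear if $y\notin O_0$. Otherwise $\xi'(y)$ lies on the edge from $e_{l(\iota)}$ to the vertex in (d), and $(\pi y,\xi'(y))\in Z$ because $n\ge1$. Both kernels have propagation at most $L$, so \eqref{eq:goal} follows.
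\end{proof}

\section{Cutting near a minimal set}

We now construct splittings over algebras in which the orbits near a given minimal set have been cut. They must respect the cuts made earlier, which depend on a parameter. The first lemma accounts for the cost of this parameter. By a \emph{circle algebra} we mean a finite direct sum of algebras $M_k$ and $M_k(C(\T))$.

\begin{lem}\label{lem:fiber}
Let $C$ be a $C^*$-algebra in which every finite set is approximately contained in a circle subalgebra. Let $P$ be a compact metrizable space, and let $C_\tau\subset C$, for $\tau\in P$, be subalgebras, each of which is AF or equal to $C$. Suppose that every $\tau$ has a neighborhood on which $C_{\tau'}\supset C_\tau$. Then
\[
 B=\{f\in C(P,C)\mid f(\tau)\in C_\tau\text{ for all }\tau\}
\]
has decomposition rank at most $\dim P+1$.
\end{lem}

\begin{proof}
Fix a finite set $F\subset B$ and $\gamma>0$. The set $P_0=\{\tau\mid C_\tau\ne C\}$ is closed. Cover it by finitely many open sets $W_j$, with points $\tau_j\in W_j\cap P_0$, such that on $W_j$ the elements of $F$ vary by less than $\gamma$ and $C_\tau\supset C_{\tau_j}$. Choose finite dimensional algebras $E_j\subset C_{\tau_j}$ containing $F(\tau_j)$ up to $\gamma$. Choose a circle algebra $C'\subset C$ which contains $F(P)$ up to $\gamma$, and so nearly contains each $E_j$ that $u_jE_ju_j^*\subset C'$ for a unitary $u_j$ with $\|u_j-1\|<\gamma$. Let $P_1\subset\bigcup W_j$ be a closed neighborhood of $P_0$. Choose continuous unitary functions $u_j(\tau)$, within $\gamma$ of $1$, which equal $1$ on $P_0$ and equal $u_j$ outside $\intr P_1$.

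Let $\Omega$ be the spectrum of $C'$. Let $X$ be obtained from $P\times\Omega$ by collapsing $\{\tau\}\times\Omega$ to a point for each $\tau\in P_1$. Then $\dim X\le\dim P+1$. Take a $(\dim P+2)$-colored partition of unity $(g_l)$ on $X$, in which each $g_l$ is supported either in the image of some $W_j\times\Omega$, or in a very small set $V\times I$ with $V\cap P_1=\varnothing$. We regard $g_l(\tau)$ as a scalar for $\tau\in P_1$, and as a central element of $C'$ otherwise.

In the first case, let $\psi_l(f)$ be the image of $f(\tau_j)$ under a conditional expectation onto $E_j$, and put $\varphi_l(x)(\tau)=g_l(\tau)u_j(\tau)xu_j(\tau)^*$. This is continuous across the boundary of $P_1$. It lies in $B$, since for $\tau\in P_0\cap W_j$ it is a multiple of $x\in C_\tau$. In the second case, let $\psi_l$ be evaluation at a point of $V$, followed by a c.p.c.\ extension to $C$ of evaluation at a point of $I$. Put $\varphi_l(x)(\tau)=g_l(\tau)x$, with $x$ regarded as a constant matrix function.

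The $\varphi_l$ have order zero, those of one color have orthogonal ranges, and $\sum\varphi_l(1)\le1$. On the support of $g_l$, the element multiplying $g_l$ in $\varphi_l\psi_l(f)$ is within $O(\gamma)$ of $f$. So $\sum\varphi_l\psi_l$ approximates $F$ within $O(\gamma)$.
\end{proof}

\begin{prop}\label{prop:local}
Suppose that $\alpha$ has no fixed points, and let $n\ge1$. Let $T$ be a compact metric space, let $O\subset Y\times T$ be open, and let $M\subset Y$ be a compact minimal set. Let $P$ be either a single point of $T$ or all of $T$. In the second case, assume that $\dim T\le n-1$, and that every $\tau\in T$ has a neighborhood on which the sections of $O$ satisfy $O_{\tau'}\supset O_\tau$.

Let $F$ be a finite set of self-adjoint contractive kernels in $O$, and let $\delta>0$. Then there is a compact set $\Lambda=\Lambda'\times\Lambda''\subset Y\times T$, with $M\cap\intr\Lambda'\ne\varnothing$ and $P\subset\intr\Lambda''$, such that $F\otimes1\subset A(Y\times T\times[0,1])$ has an $(n,\delta)$-splitting over
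\[
 A\big((O\times[0,1])\setminus(\Lambda\times\{1\})\big).
\]
Writing $s$ for the coordinate on $[0,1]$, we can arrange that $b$ is a continuous function equal to $1$ at $s=0$, that $\varphi_i$ and $\mu_i$ vanish at $s=0$, and that $\psi_i$ factors through evaluation at $s=0$.
\end{prop}

\begin{proof}
\emph{Step 1: a model.}
If $M$ is a periodic orbit, put $M'=M$ and $p=\id$. Otherwise, choose a surjection $\chi$ from the Cantor set onto $M$. Take a minimal subset of the shift on the space of two-sided sequences $(c_k)$ with $\chi(c_{k+1})=\alpha_1\chi(c_k)$. This is a Cantor minimal system, and its suspension $M'$ has a factor map $p\colon M'\to M$.

In both cases $M'$ is a one dimensional minimal flow, and $A(M')$ is locally approximated by circle subalgebras. Indeed, by \cite{Gr} it is the stabilization of $C(\T)$ or of the crossed product of a Cantor minimal system, and the latter has this property by \cite[Theorem 2.1]{Put}. By Lemma~\ref{lem:segments}, every proper open subset of $M'$ has an AF algebra. Let
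\[
 O'=\{(x,\tau)\in M'\times P\mid(p(x),\tau)\in O\},\qquad B=A(O').
\]
A partition of unity on $P$ shows that $B$ has the form in Lemma~\ref{lem:fiber}, with $C_\tau=A(O'_\tau)$. So $\dr B\le n$. Pulling back kernels gives a $*$-homomorphism $p^*\colon A(O)\to B$.

\emph{Step 2: realizing the model near $M$.}
Let $\mathcal D\subset A(O)_\infty$ be the closure of the set of sequences of kernels in $O$ with uniformly bounded propagation and supremum norm. Fix $x_0\in M'$ and put $y_0=p(x_0)$. We will choose $(1/m)$-slow functions $k_m\colon Y\times T\to[0,1]$, equal to $1$ near $\alpha_{[-m,m]}(y_0)\times P$. Then $k=(k_m)$ is a central multiplier of $\mathcal D$, and $\mathcal N=\{x\in\mathcal D\mid kx=0\}$ is an ideal. We claim that the $k_m$ can be chosen so that there is a $*$-homomorphism
\[
 \omega\colon B\to\mathcal D/\mathcal N\quad\text{with}\quad\omega(p^*a)=a+\mathcal N\quad(a\in A(O)).
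\]

If $M$ is periodic, use Lemma~\ref{lem:slow} to choose $k_m$ equal to $1$ near $M\times P$ and supported within $1/m$ of this set. The map $p^*$ is onto and $k$ annihilates its kernel, so $\omega$ exists.

Otherwise, choose a tube $U_m=\alpha_{(-4m,4m)}(S_m)$, with $y_0\in S_m$, so thin that $\dist(\alpha_ry,\alpha_ry_0)<1/m$ for $y\in S_m$ and $|r|<4m$. Let $N_m$ be the open $(1/m)$-neighborhood of $P$ in $T$. Choose $k_m$ with compact support in $\alpha_{(-3m,3m)}(S_m)\times N_m$. Choose $w_m\in C_c(U_m\times N_m)$, with values in $[0,1]$, equal to $1$ on $\alpha_{[-m,m]}(\supp k_m)$. Let $\tau\mapsto\bar\tau$ be the retraction of $T$ onto $P$. For a kernel $a$ in $O'$, put
\[
 a^{(m)}(\alpha_ry,\tau,t)=w_m(\alpha_ry,\tau)\,a(\alpha_rx_0,\bar\tau,t)\,w_m(\alpha_{r-t}y,\tau)
\]
for $y\in S_m$ and $|r|,|r-t|<4m$, and put $a^{(m)}=0$ elsewhere.

The paths in the support of $a^{(m)}$ lie within $1/m$ of a fixed compact subset of $O$. So $a^{(m)}$ is a kernel in $O$ for large $m$. As an element of $C_0(S_m\times T)\otimes\K$, it is a compression of regular representations of $a$ at $x_0$, so $\|a^{(m)}\|\le\|a\|$. The map $a\mapsto a^{(m)}$ preserves adjoints, and $k_m(a_1^{(m)}a_2^{(m)}-(a_1a_2)^{(m)})=0$ for large $m$. Thus $a\mapsto(a^{(m)})+\mathcal N$ extends to a $*$-homomorphism $\omega$ on $B$. For a kernel $a$ in $O$, uniform continuity gives $k_m((p^*a)^{(m)}-a)\to0$. This proves the claim.

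\emph{Step 3: the splitting.}
Choose a compact product neighborhood $\Lambda_m$ of $\{y_0\}\times P$ such that $k_m=1$ on $\alpha_{[-m,m]}(\Lambda_m)$. Let $J_m=A((O\times[0,1])\setminus(\Lambda_m\times\{1\}))$ and $b_m=1-sk_m$. If $a$ is a kernel in $O$ of propagation at most $m$, then $b_ma\in J_m$, because $b_ma$ vanishes at every pair whose path meets $\Lambda_m\times\{1\}$.

Take a tight $(n,\delta/2)$-approximation $(\psi_i^B,\varphi_i^B)$ of $p^*F$ in $B$. Lift $\omega\varphi_i^B$ to order zero maps $\bar\varphi_i\colon E_i\to\mathcal D$. The maps $sk\bar\varphi_i$ and $(1-sk)sk\bar\varphi_i$ have order zero, and the second takes values in $\prod J_m/\bigoplus J_m$. Lift them to sequences $\varphi_{i,m}$ and $\mu_{i,m}$ of order zero maps which vanish at $s=0$, with $\mu_{i,m}$ taking values in $J_m$. Let $\psi_i$ be evaluation at $s=0$, followed by a c.p.c.\ extension of $\psi_i^Bp^*$. Since $\|kx\|\le\|x+\mathcal N\|$ for $x\in\mathcal D$, the second and third expressions in \eqref{eq:split} have norm at most $\delta/2$ in the limit. The other two tend to $0$. So a large $m$ gives the splitting.
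\end{proof}

\section{The main result}

We now combine the preceding sections.

\begin{thm}\label{thm:main}
Let $\alpha$ be a flow on a second countable, locally compact Hausdorff space $Y$ of finite covering dimension, and let
\[
 m(\alpha)=\max\{\dim\Yf+1,\ \dim\Yp,\ \dim\Yn-1\}.
\]
Then $\dimnuc(C_0(Y)\rtimes\R)=\max\{m(\alpha),1\}$, unless $C_0(Y)\rtimes\R$ is AF. In the latter case $m(\alpha)=0$ and the nuclear dimension is $0$. This exception does not occur if $Y$ is compact and nonempty.
\end{thm}

\begin{proof}
If $Y$ is compact and nonempty, then $K_1(A(Y))\cong K^0(Y)\ne0$ by Connes' Thom isomorphism, so $A(Y)$ is not AF. In view of Proposition~\ref{prop:lower}, it remains to show that $\dimnuc A(Y)\le n$, where $n=\max\{m(\alpha),1\}$. The quotient $C_0(\Yf\times\R)$ has decomposition rank at most $n$. By Theorem~\ref{thm:ext}, we may therefore replace $Y$ by $Y\setminus\Yf$ and assume that there are no fixed points.

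Fix a finite set $F_0$ of kernels and $\eps_0>0$. Choose a relatively compact open set $O_0$ such that these are kernels in $O_0$. Let $K_0$ be the compact set of points whose whole orbit lies in $\overline{O_0}$.

\emph{Step 1: choosing the cuts.}
For $j=0,\dots,n$ we construct a star $\Gamma_j=\Gamma(I_j)$ and compact sets $\Lambda_{j,\kappa}\subset Y\times T_j$, for $\kappa\in I_j$. Here $T_j=\Gamma_0\times\dots\times\Gamma_{j-1}$, and $T_0$ is a point. We put
\[
 O_{j+1}=(O_j\times\Gamma_j)\setminus\bigcup_{\kappa\in I_j}\Lambda_{j,\kappa}\times\{e_\kappa\}\ \subset\ Y\times T_{j+1}.
\]
At the same time we construct a finite set $F_{j+1}$ of kernels in $O_{j+1}$, and $\eps_{j+1}>0$.

Given $F_j$ and $\eps_j$, take $\delta$ from Proposition~\ref{prop:merge} for $\eps_j$. Suppose first that $j<n$. Then $\dim T_j\le n-1$. The earlier sets will have the form $\Lambda_{i,\kappa}=\Lambda'_{i,\kappa}\times T_i$, so the sections of $O_j$ satisfy the hypothesis of Proposition~\ref{prop:local}. Apply that proposition to $O_j$, $F_j$ and $P=T_j$, for each minimal set $M\subset K_0$. Every orbit in $K_0$ has a minimal set in its closure, so it meets the interior of one of the resulting sets $\Lambda'$. By compactness, finitely many of them suffice; call them $\Lambda'_{j,\kappa}$, for $\kappa\in I_j$. Thus
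\begin{equation}\label{eq:meet}
 \text{every orbit in $K_0$ meets $\intr\Lambda'_{j,\kappa}$ for some }\kappa\in I_j\qquad(j<n).
\end{equation}

For $j=n$, apply Proposition~\ref{prop:local} to all minimal sets $M\subset K_0$ and all single points $P$ of $T_n$. By compactness of $K_0\times T_n$, there are finitely many of the resulting sets, denoted $\Lambda_{n,\kappa}$, and numbers $L_0,\gamma_0>0$, with the following property. For each $(y,\tau)\in K_0\times T_n$ there are $\kappa\in I_n$ and $|t|\le L_0$ such that
\begin{equation}\label{eq:last}
 (\alpha_ty,\tau')\in\intr\Lambda_{n,\kappa}\quad\text{whenever }\dist(\tau,\tau')\le\gamma_0 .
\end{equation}

In either case, place the splitting with index $\kappa$ on the $\kappa$-th branch of $\Gamma_j$. The functions $b$ agree at the center, and the order zero maps on different branches are orthogonal. So, taking direct sums of the finite dimensional algebras, we get an $(n,\delta)$-splitting of $F_j\otimes1$ over $A(O_{j+1})$. Proposition~\ref{prop:merge} now provides $F_{j+1}$ and $\eps_{j+1}$.

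Put $T=T_{n+1}$. By construction, every sufficiently multiplicative c.p.c.\ map $\Phi$ on $A(Y\times T)$ satisfies
\begin{equation}\label{eq:chain}
 d_n(\Phi,F_{n+1})<\eps_{n+1}\ \Longrightarrow\ d_n(\Phi,F_0\otimes1)<\eps_0 .
\end{equation}

\emph{Step 2: choosing between the cuts.}
We claim that for every $L\ge L_0/\gamma_0$ there is a $(1/L)$-slow map $\sigma\colon Y\to T$ such that the open set
\[
 O_\sigma=\{y\in Y\mid(y,\sigma(y))\in O_{n+1}\}
\]
contains no full orbit.

Take $R$ from Corollary~\ref{cor:marker} for $L+L_0$. Let $Z$ be the set of points of $K_0$ of period at most $R$. By Lemma~\ref{lem:per}, $\dim Z/\R\le n-1$. By \eqref{eq:meet}, for each $j<n$ the images of the sets $Z\cap\intr\Lambda'_{j,\kappa}$ form an open cover of $Z/\R$. Take an $n$-colored common refinement of these $n$ covers, and assign each set of color $j$ to a member of the $j$-th cover containing it. This gives compact invariant sets $C_{j,\kappa}$ which cover $Z$ and are disjoint for fixed $j$, such that every orbit in $C_{j,\kappa}$ meets $\intr\Lambda'_{j,\kappa}$. Lemma~\ref{lem:slow} gives $(1/L)$-slow maps $\sigma_j\colon Y\to\Gamma_j$ equal to $e_\kappa$ near $C_{j,\kappa}$.

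Put $\sigma'=(\sigma_0,\dots,\sigma_{n-1})$ and $O'=\{y\mid(y,\sigma'(y))\in O_n\}$. Every orbit in $Z$ leaves $\overline{O'}$. So the compact set $K_1\subset K_0$ of points whose whole orbit lies in $\overline{O'}$ has no point of period at most $R$. Since $\sigma'$ is $(\gamma_0/L_0)$-slow, \eqref{eq:last} shows that the open sets
\[
 \{y\mid(\alpha_ty,\sigma'(\alpha_ty))\in\intr\Lambda_{n,\kappa}\},\qquad\kappa\in I_n,\ |t|\le L_0,
\]
cover $K_1$. Apply Corollary~\ref{cor:marker} to this cover. Move each resulting set by the corresponding time $t$, and group the sets according to $\kappa$. We obtain compact sets $C_{n,\kappa}$ which together meet every orbit in $K_1$, such that the sets $\alpha_{[-L,L]}(C_{n,\kappa})$ are disjoint and $(y,\sigma'(y))\in\Lambda_{n,\kappa}$ for $y\in C_{n,\kappa}$. Let $\sigma_n$ be the map given by Lemma~\ref{lem:slow}, and put $\sigma=(\sigma',\sigma_n)$. An orbit contained in $O_\sigma$ would lie in $K_1$, and so would meet some $C_{n,\kappa}$. But $C_{n,\kappa}$ is disjoint from $O_\sigma$. This proves the claim.

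\emph{Step 3: conclusion.}
For large $m$, let $\sigma^{(m)}$ be given by Step 2 with $L=m$. For $f\in C(T)$, the sequence $(f\circ\sigma^{(m)})_m$ asymptotically commutes with $A(Y)$. So $a\otimes f\mapsto((f\circ\sigma^{(m)})a)_m$ defines a $*$-homomorphism $A(Y\times T)\to A(Y)_\infty$. It sends a kernel $x$ to the class of the sequence
\[
 x_m(y,t)=x(y,\sigma^{(m)}(y),t).
\]
By the Choi--Effros theorem, it lifts to a sequence of c.p.c.\ maps $\Phi_m$.

Let $x\in F_{n+1}$. The paths in its support lie in a compact subset of $O_{n+1}$, and $\sigma^{(m)}$ is nearly constant along them. Hence $x_m\in A(O_{\sigma^{(m)}})$ for large $m$. By Proposition~\ref{prop:recurrent}, the inclusion of this algebra into $A(Y)$ can be approximated on the elements $x_m$ by $(n+1)$-colored maps, which we extend to $A(Y)$. Composing them with $\Phi_m$ shows that $d_n(\Phi_m,F_{n+1})\to0$. By \eqref{eq:chain}, $d_n(\Phi_m,F_0\otimes1)<\eps_0$ for large $m$. Since $\Phi_m(a\otimes1)\to a$, we conclude that $d_n(\id,F_0)\le\eps_0$.
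\end{proof}

\begin{cor}
For any flow on a nonempty space $Y$ as above,
\[
 \dimnuc(C_0(Y)\rtimes\R)\le\dim Y+1,
\]
with equality if and only if $\dim\Yf=\dim Y$. The inequality also holds without second countability.
\end{cor}

\begin{proof}
The first part is immediate from Theorem~\ref{thm:main}; note that a flow on a zero dimensional space is trivial. In general, $C_0(Y)$ is an inductive limit of invariant separable subalgebras whose spectra have dimension at most $\dim Y$, by \cite[Lemma 1.3]{HW1}. The crossed product is the limit of the corresponding crossed products.
\end{proof}

As in \cite{HW2}, the suspension transfers the result to homeomorphisms. In our case nothing is lost in the transfer.

\begin{cor}\label{cor:Z}
Let $X$ be a second countable, locally compact Hausdorff space of finite covering dimension, with a homeomorphism. Let $X_{\mathrm{per}}$ be the set of periodic points, including the fixed points, and let $X_{\mathrm{nr}}$ be the set of non-recurrent points. Then, unless $C_0(X)\rtimes\Z$ is AF,
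\[
 \dimnuc(C_0(X)\rtimes\Z)=\max\{\dim X_{\mathrm{per}}+1,\ \dim X_{\mathrm{nr}},\ 1\}\le\dim X+1 .
\]
The exception does not occur if $X$ is compact and nonempty.
\end{cor}

\begin{proof}
The suspension flow has no fixed points, and its crossed product is stably isomorphic to $C_0(X)\rtimes\Z$ by \cite{Gr}. Its periodic and non-recurrent sets are the suspensions of $X_{\mathrm{per}}$ and $X_{\mathrm{nr}}$. Suspension raises the dimension of a nonempty $\sigma$-compact set by one. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{eg}
Every homeomorphism of the Cantor set gives a crossed product of nuclear dimension one. This applies to the full shift, and hence to the $C^*$-algebra of the lamplighter group $(\Z/2\Z)\wr\Z$.

For a hyperbolic automorphism $g$ of $\T^2$, the periodic points are countable and dense. So $X_{\mathrm{nr}}$ has empty interior, and has dimension at most one. Therefore $C^*(\Z^2\rtimes_g\Z)$ has nuclear dimension one. For $(x,y)\mapsto(x,x+y)$, all points are recurrent and the periodic set has dimension one. Therefore the $C^*$-algebra of the discrete Heisenberg group has nuclear dimension two.
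\end{eg}

\section{Orientable line foliations}

We finish with the application that motivated the last part of \cite{HW2}, to which we refer for the definitions.

\begin{cor}\label{cor:foliation}
Let $\mathcal F$ be an orientable line foliation of a nonempty, second countable, locally compact Hausdorff space $Y$ of finite covering dimension. Let $G_{\mathcal F}$ be its holonomy groupoid, and let $Y_c$ be the union of the leaves which are circles. Then
\[
 \dimnuc C^*(G_{\mathcal F})\le\max\{\dim Y_c,\ \dim Y-1,\ 1\}\le\dim Y .
\]
\end{cor}

\begin{proof}
By Whitney's theorem \cite[Theorem 27A]{Wh}, the leaves are the orbits of a flow without fixed points, and then $\Yp=Y_c$. By \cite[Section 10]{HW2}, the algebra $C^*(G_{\mathcal F})$ is Morita equivalent to a quotient of the crossed product by this flow. Apply Theorem~\ref{thm:main}.
\end{proof}

Here we obtain only an upper bound. Circle leaves with trivial holonomy contribute less to $C^*(G_{\mathcal F})$ than to the crossed product, and we do not compute the exact value for every foliation.

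\end{document}
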